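\documentclass[11pt,a4paper]{article}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{exam}[teo]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Dv}{\mathcal{D}_{\mathrm{vol}}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathsf{D}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\title{\textbf{Blow-up in magnetic relaxation and optimal transport\\ via gradient flows on diffeomorphism groups}}
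\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $L^2$ gradient flow of a transport cost on the group of volume-preserving diffeomorphisms. In every dimension $n\ge2$, and for every smooth cost whose mixed Hessian is not identically zero, we find smooth solutions that blow up in finite time. In particular, Moffatt's magnetic relaxation equation with Darcy's law develops an infinite current from a smooth, compactly supported field in $\R^3$, and the Angenent--Haker--Tannenbaum flow breaks down from a smooth diffeomorphism.

\medskip
\noindent\textbf{AMS 2020:} 35B44 (primary); 58D05, 76W05, 49Q22 (secondary)
\end{abstract}

\section{Introduction}

Relaxation methods search for an equilibrium by stirring a given field with an incompressible flow that lowers its energy. They are used in plasma physics, topological hydrodynamics, optimal transport and image registration. Their appeal is that stirring preserves the topology of a vector field and the distribution of a map. This is guaranteed for as long as the flow is smooth.

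The first example goes back to Moffatt~\cite{Mo85,Mo21}. A divergence-free field $B$ evolves by the \emph{magnetic relaxation equation}
\begin{equation}\label{eq:mre}
 \partial_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad u=\PP(B\cdot\nabla B),
\end{equation}
where $\PP$ is the Leray projection. Brenier~\cite{Br14} constructed global dissipative solutions in two dimensions. Beekie, Friedlander and Vicol~\cite{BFV}, working on the $n$-torus, replaced $\PP$ by $(-\Delta)^{-\gamma}\PP$. They proved local well-posedness for $\gamma\ge0$ and global well-posedness for $\gamma>1+n/2$, and asked whether singularities can form in the remaining range. The borderline exponent is treated in~\cite{Tan}. Blow-up is known for an effective equation of a one-dimensional resistive model~\cite{CSV}, but to our knowledge not for~\eqref{eq:mre}.

The second example is the flow of Angenent, Haker and Tannenbaum (AHT)~\cite{AHT}, designed to compute optimal transport maps for image registration~\cite{HZTA}. For the quadratic cost it reads (cf.~\cite{Br09})
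\begin{equation}\label{eq:aht}
 \partial_ty+u\cdot\nabla y=0,\qquad u=\PP(y-\id).
\end{equation}
One starts from a diffeomorphism $y_0$ that sends Lebesgue measure to the target measure, and hopes to reach the optimal map. Nguyen and Nguyen~\cite{NN} confirmed this for small, regular perturbations of gradients of uniformly convex functions. For large data, Lipschitz blow-up was recorded as an open question by Mecherbet and Sueur~\cite{MS}.

In this paper we treat both equations through a single gradient flow. Let $M$ be $\R^n$ or $\T^n=\R^n/2\mathbb Z^n$, with $n\ge2$. Let $\Dv(M)$ be the group of volume-preserving diffeomorphisms $\vp$ of $\R^n$ with $\vp-\id\in H^\infty(M)=\bigcap_mH^m(M)$. By a \emph{cost} we mean a function $c\in C^\infty(\R^n\times\R^n)$ with the following property.
\begin{itemize}
\item[(C)] The map $g(a,v)=\nabla_xc(a,a+v)$ is defined on $M\times\R^n$. It is bounded for bounded $v$, as is each of its derivatives, and $g(\cdot,0)\in H^\infty(M)$.
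\end{itemize}
The derivative of $E(\vp)=\int_Mc(a,\vp(a))\,da$ in the direction $\eta\circ\vp$ is $\int_MY\cdot\eta$, with $Y$ as below. Hence the gradient flow of $E$ for the right-invariant $L^2$ metric is
\begin{equation}\label{eq:flow}
 \dot\vp=-(\PP Y)\circ\vp,\qquad Y(x)=(\nabla_xc)\big(\vp^{-1}(x),x\big).
\end{equation}
We determine exactly when it is complete.

\begin{teo}\label{teo:main}
Let $c$ be a cost. All solutions of~\eqref{eq:flow} with data in $\Dv(M)$ are global if and only if $\partial_a\nabla_xc\equiv0$.

More precisely, let $\psi\in\Dv(M)$ satisfy $\partial_a\nabla_xc(a_0,\psi(a_0))\neq0$ at some point $a_0$, and let $\delta>0$. Then there are $T\in(0,\delta)$ and a solution $\vp\colon[0,T)\to\Dv(M)$ with
\[
 \sup_{t<T}\|\vp(t)-\psi\|_{L^\infty}\le\delta,\qquad \lim_{t\to T}\|DY(t)\|_{L^\infty}=\infty .
\]
\end{teo}

The construction respects symmetries, and it gives the following answers to the two questions above.

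\begin{teo}\label{teo:appl}\leavevmode
\begin{enumerate}
\item Let $n\ge3$. There is a divergence-free $B_0\in C_c^\infty(\R^n,\R^n)$ for which the unique smooth solution of~\eqref{eq:mre} has a finite lifespan $T$. The field stays bounded and supported in a fixed ball, while $\|\operatorname{curl}B(t)\|_{L^\infty}\to\infty$ as $t\to T$.
\item Let $n\ge2$ and let $y_*$ be any diffeomorphism with $y_*-\id\in H^\infty(M)$, for instance an optimal map. Arbitrarily close to $y_*$ in $L^\infty$ there is a smooth diffeomorphism $y_0$, with the same image measure, for which the solution of~\eqref{eq:aht} satisfies $\|Dy(t)\|_{L^\infty}\to\infty$ in finite time. The same holds on $[0,1]^n$ with impermeable walls, provided $y_*$ extends smoothly by reflection.
\end{enumerate}
\end{teo}

Part 1 concerns $\gamma=0$ on the whole space. We make no claim for $\gamma>0$, for $n=2$, or for periodic magnetic fields.

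The closest earlier results concern the incompressible porous media (IPM) equation, which is the case $c=\rho_0(a)x_2$, $n=2$. C\'ordoba and Mart\'inez-Zoroa~\cite{CMZ} obtained blow-up with a smooth source by nesting oscillatory layers; see also~\cite{ABC}. Zheng~\cite{Zh1} and Dai~\cite{Dai} recently removed the source on $\T^2$. Their solutions also solve the AHT system for the degenerate maps $y=(0,-\rho)$, whose image is a segment. They do not cover diffeomorphisms, nor equation~\eqref{eq:mre}.

The amplification mechanism we use is that of~\cite{Zh1}. A slightly tilted layer rotates a finer wave, with a gain exponential in the inverse tilt, and an asymmetric wave profile bounds the pressure Hessian on one side. The latter device originates in OpenAI's construction for the Euler equations; see the exposition~\cite{Zh2}. For a general cost the advected quantity is a whole diffeomorphism, and two further obstacles appear. A wave has $n$ polarizations, of which the mechanism acts on only one, so the others must be eliminated to all orders. Moreover, every layer must be an exact volume-preserving rearrangement.

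Our analytic tool is the idea behind the well-posedness theorem of Balehowsky, Karlsson and Modin~\cite{BKM}, who adapted the method of Ebin and Marsden~\cite{EM} to gradient flows. The momentum $\PP Y$ is not a smooth function of a Sobolev diffeomorphism $\vp$, but its right translate is, so~\eqref{eq:flow} is a smooth ordinary differential equation. We use this in three ways. The flow can be run backwards, so we construct a singular state that becomes smooth instantly. Approximate solutions can be corrected with no loss of derivatives. Finally, by right-invariance all derivatives of the vector field grow only polynomially, which gives polynomial control of every Sobolev norm.

Section~\ref{sec:sobolev} sets up the differential equation and Section~\ref{sec:stab} its stability theory. In Section~\ref{sec:waves} we show that a layer damps a suitable wave, and in Section~\ref{sec:insert} that inserting this wave creates a sharper layer. The two theorems are proved in Section~\ref{sec:proof}.

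\section{Sobolev setting for the gradient flow}\label{sec:sobolev}

\subsection{Smoothness of the vector field}
Fix an integer $s>1+n/2$, and let $\cD^s(M)$ be the Hilbert manifold of $C^1$ diffeomorphisms with $\vp-\id\in H^s(M)$. We write
\[
 F=D\vp,\qquad f=\nabla_xc,\qquad p\otimes q=pq^{\top},\qquad |\vp|_m=2+\|\vp-\id\|_{H^m}\quad(m\ge s).
\]
For volume-preserving maps $F^{-1}$ is a polynomial in $F$. The chain rule and the Sobolev product rules (cf.~\cite{IKT}) then give, for $l\le m$,
\begin{equation}\label{eq:comp}
 \|w\circ\vp^{\pm1}\|_{H^l}\le|\vp|_m^{C_m}\|w\|_{H^l},\qquad |\vp\circ\Psi|_m\le|\vp|_m|\Psi|_m^{C_m}.
\end{equation}
Let $R_\vp w=w\circ\vp$ and $\PP_\vp=R_\vp\PP R_\vp^{-1}$.

\begin{lem}\label{lem:smooth}
The map $\vp\mapsto\PP_\vp$ is smooth from $\cD^s(M)$ to the bounded operators on $H^s$. If $\vp$ preserves volume, its $l$th derivative is bounded by $|\vp|_s^{C_l}$ on the $H^s$ ball of radius $|\vp|_s^{-C}$ around $\vp$.
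\end{lem}

\begin{proof}
Put $Q=1-\PP$ and $J=\det F$. By the Piola identity, $\PP_\vp w=w-F^{-\top}z$, where $z\in QH^{s-1}$ solves
\[
 Q(JF^{-1}F^{-\top}z)=Q(JF^{-1}w).
\]
Since $H^{s-1}$ is an algebra, a Neumann series shows that $\PP_\vp$ is analytic near $\vp=\id$ as an operator on $H^{s-1}$. As $\PP$ commutes with derivatives,
\[
 \partial_i(\PP_\vp w)=\sum_lF_{li}\,\PP_\vp\big(Dw\,F^{-1}e_l\big),
\]
so the same is true on $H^s$. The general case follows from~\eqref{eq:comp} and the identity $\PP_{\vp+e}=R_\vp\PP_{\id+e\circ\vp^{-1}}R_\vp^{-1}$.
\end{proof}

Until the end of the proof of Theorem~\ref{teo:main} we reverse time in~\eqref{eq:flow}. Thus a \emph{solution} means a solution of
\begin{equation}\label{eq:ode}
 \dot\vp=\cV(\vp),\qquad \cV(\vp)=\PP_\vp f(\cdot,\vp),
\end{equation}
on an interval $[0,T]$ with $T\le1$. By (C), the map $(x,v)\mapsto g(\cdot+x,v)$ is smooth from $\R^n\times H^s$ to $H^s$. Its derivatives are polynomially bounded in $\|v\|_{H^s}$ when $\|v\|_{L^\infty}$ is bounded. So $\cV$ is smooth and obeys the bounds of Lemma~\ref{lem:smooth}, with constants that depend on a bound for $\|\vp-\id\|_{L^\infty}$. Solutions exist locally and are unique. They preserve volume if the datum does.

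\begin{lem}\label{lem:noloss}
A solution in $\cD^s(M)$ with $\vp(0)\in\Dv(M)$ stays in $\Dv(M)$. With $v=\vp-\id$ and any multi-index $\iota\ne0$,
\begin{equation}\label{eq:noloss}
 \big\|\big(\partial_t-\cV'(\vp)\big)\partial^\iota v\big\|_{H^s}\le|\vp|_{s+|\iota|-1}^{C_\iota}.
\end{equation}
\end{lem}

\begin{proof}
We use the translation argument of~\cite{EM}. The translate $v_x=v(\cdot+x)$ solves $\dot v_x=\PP_{\id+v_x}g(\cdot+x,v_x)$. This equation and its datum depend smoothly on $x$ in $H^s$, hence so does $v_x(t)$. Apply $\partial_x^\iota$ at $x=0$. Apart from $\cV'(\vp)\partial^\iota v$, each term is a derivative of the right-hand side evaluated on derivatives of $v$ of order less than $|\iota|$.
\end{proof}

\subsection{Symmetries}\label{sec:sym}
We allow a symmetry group $\Gamma$, with $c(\gamma a,\gamma x)=c(a,x)$ for $\gamma\in\Gamma$, of one of three types:
\begin{enumerate}
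\item[(a)] the trivial group;
\item[(b)] the group generated by the coordinate reflections, when $M=\T^n$;
\item[(c)] $O(2)$ acting on $(x_1,x_2)$, when $M=\R^n$ and $n\ge3$.
\end{enumerate}
Let $\Sigma=\R^n$ in cases (a) and (b), and $\Sigma=\{x_2=0\}$ in case (c). Equivariant maps preserve $\Sigma$. A point of $\Sigma$ is \emph{regular} unless it lies on a wall $\{x_i\in\mathbb Z\}$ in case (b), or on the axis $\{x_1=x_2=0\}$ in case (c). Functions and $\Sigma$-valued vector fields given on a small ball $U\subset\Sigma$ of regular points extend equivariantly to the open set $\Gamma U$. We make this extension tacitly. By uniqueness, equivariant data give equivariant solutions.

\begin{exam}\label{ex:mre}
In case (c), let $Z(x)=(-x_2,x_1,0,\dots,0)$, let $q_0\in C_c^\infty$ be invariant, and take $c(a,x)=\frac12q_0(a)^2|Z(x)|^2$. For equivariant $\vp$ we have $\vp_*Z=Z$. Hence
\[
 B:=\vp_*(q_0Z)=qZ,\qquad q=q_0\circ\vp^{-1},
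\]
is divergence-free and $B\cdot\nabla B=-q^2(x_1,x_2,0,\dots,0)=-Y$. Thus $E=\frac12\|B\|_{L^2}^2$, and equivariant solutions of~\eqref{eq:flow} yield solutions of~\eqref{eq:mre}.
\end{exam}

\section{Stability of the flow}\label{sec:stab}

To a smooth path $\vp\colon[0,T]\to\Dv(M)$, not necessarily a solution, we attach the following matrix functions of $(t,a)$ and the following operator:
\begin{gather*}
 S=\partial_af(a,\vp)F^{-1},\qquad L=\dot FF^{-1},\qquad K=S-L,\\
 \cA b=\cQ(SFb),\qquad\text{where }\cQ=F^{-1}\PP_\vp .
\end{gather*}
The range of $\cQ$ consists of divergence-free fields. Along a solution with $Y=u+\nabla p$, the matrix $K$ is $\nabla^2p-\nabla_x^2c$ in Lagrangian variables. We write $K\ge-\lambda$ if $\eta\cdot K\eta\ge-\lambda|\eta|^2$ for all $t$, $a$ and $\eta$.

\begin{defin}
The path is \emph{$R$-stable} if $\|\vp-\id\|_{L^\infty}\le R$ and $K\ge-R$.
\end{defin}

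In this section, constants depend only on $M$, $c$, $R$ and the Sobolev index.

\begin{lem}\label{lem:linear}
Let $\vp$ be $R$-stable, let $m\ge0$, and suppose $|\vp(t)|_{m+s}\le\Lambda$. If $\partial_tb+\cA b=z$, then
\[
 \|b(t)\|_{H^m}\le\Lambda^{C_m}\Big(\|b(0)\|_{H^m}+\int_0^t\|z\|_{H^m}\Big).
\]
\end{lem}

\begin{proof}
By density we may assume that $b$ and $z$ are smooth. Write $b=b_1+b_2$ with $b_1=b(0)+\int_0^tz$. Then $\partial_tb_2=-\cA b$ and $b_2(0)=0$, so $b_2$ is divergence-free. Put $\eta_i=(Fb_i)\circ\vp^{-1}$ and $u=\dot\vp\circ\vp^{-1}$, and read the matrices in Eulerian variables. Then
\[
 (\partial_t+u\cdot\nabla)\eta_2=L\eta_2-\PP(S\eta_2+S\eta_1).
\]
Since $u$ and $\eta_2$ are divergence-free,
\[
 \frac12\frac{d}{dt}\|\eta_2\|_{L^2}^2=-\int\eta_2\cdot(K\eta_2+S\eta_1)\le R\|\eta_2\|_{L^2}^2+\Lambda^C\|\eta_1\|_{L^2}\|\eta_2\|_{L^2}.
\]
This settles $m=0$.

For $m\ge1$, the derivative $\partial_ib$ solves the same equation with source $\partial_iz-[\partial_i,\cA]b$. By induction it suffices to bound $[\partial_i,\cA]$ on $H^{m-1}$ by $\Lambda^{C_m}$. Terms where $\partial_i$ falls on a matrix are handled by~\eqref{eq:comp}. The remaining term contains
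\[
 [\partial_i,\PP_\vp]=R_\vp[X\cdot\nabla,\PP]R_\vp^{-1},\qquad X=(\partial_i\vp-e_i)\circ\vp^{-1}.
\]
The symbol of $\PP$ satisfies $|\kappa'|\,|\PP(\kappa)-\PP(\kappa')|\le C|\kappa-\kappa'|$. By Young's inequality, $[X\cdot\nabla,\PP]$ has norm at most $C\|X\|_{H^{m-1+s}}$ on $H^{m-1}$.
\end{proof}

\begin{prop}\label{prop:shadow}
There is $N_0$ with the following property. Let $\bar\vp$ be $R$-stable with $|\bar\vp(t)|_{2s}\le\Lambda$, let $r=\dot{\bar\vp}-\cV(\bar\vp)$, and suppose $\rho:=\sup_t\|r\|_{H^{s+1}}\le\Lambda^{-N_0}$. Then the solution with $\vp(0)=\bar\vp(0)$ exists on $[0,T]$, and
\begin{gather}
 \|\vp-\bar\vp\|_{H^s}+\|\dot\vp-\dot{\bar\vp}\|_{H^s}\le\Lambda^C\rho,\label{eq:close}\\
 |\vp(t)|_m\le\big(\Lambda\,|\vp(0)|_m\big)^{C_m}\qquad\text{for all }m\ge s.\label{eq:allnorms}
\end{gather}
\end{prop}

\begin{proof}
Let $F$ and $\cA$ belong to $\bar\vp$. Varying $\bar\vp$ by $Fb$ varies $\bar\vp^{-1}$ by $-b\circ\bar\vp^{-1}$. Hence $\cV'(\bar\vp)Fb=D(\cV(\bar\vp))\,b-F\cA b$, and so
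\[
 \big(\partial_t-\cV'(\bar\vp)\big)(Fb)=F(\partial_t+\cA)b+(Dr)b .
\]
For large $N_0$ the last term can be absorbed in the estimate of Lemma~\ref{lem:linear}. Thus the Cauchy problem for $\partial_t-\cV'(\bar\vp)$ satisfies that estimate in $H^s$.

By Lemma~\ref{lem:smooth}, the difference $e=\vp-\bar\vp$ obeys
\[
 \|e(t)\|_{H^s}\le\Lambda^C\big(\rho+\sup_{[0,t]}\|e\|_{H^s}^2\big)
\]
as long as it stays in a ball of radius $\Lambda^{-C}$. For large $N_0$, a continuity argument gives existence on $[0,T]$ and~\eqref{eq:close}.

Now $\cV'(\vp)-\cV'(\bar\vp)$ has norm at most $\Lambda^C\rho$. Therefore $\partial_t-\cV'(\vp)$ satisfies the same polynomial estimate in $H^s$. Applying it to~\eqref{eq:noloss} yields~\eqref{eq:allnorms} by induction on $m$.
\end{proof}

\section{Layers and waves}\label{sec:waves}

The scales of the construction are
\[
 k_j=e^{(j!)^2},\qquad \mu_j=k_{j-1}^{\,j}=k_j^{1/j},\qquad \theta_j=(j!)^{-3}.
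\]
Fix $R$, $T$, exponents $(p_m)_{m\ge s}$, and a compact set $\mathcal N\subset\Sigma$ of regular points. A \emph{solution of level $j$} is an equivariant $R$-stable solution on $[0,T]$ such that
\[
 |\vp(t)|_m\le k_j^{p_m}\qquad\text{for all }m\ge s.
\]
By~\eqref{eq:ode}, each Sobolev norm of $\dot\vp$ is then also bounded by a power of $k_j$. In this section and the next we abbreviate
\[
 \mu=\mu_{j+1},\qquad k=k_{j+1},\qquad\eps=1/k .
\]
Constants $C$ may depend on the fixed data, on a number of derivatives and on an order of expansion. They never depend on $j$ or on the solution. For any given $C$ we have $k_j^C\le\mu^{1/4}$ and $\mu^C\le k^{1/4}$ once $j$ is large.

\begin{defin}\label{def:layer}
A path has a \emph{$j$-layer} at $a_*$ if there are orthonormal $\nu,\omega\in\Sigma$ and $\theta\in[\theta_j/2,2\theta_j]$ such that, with $G=\mu_j$,
\begin{equation}\label{eq:layer}
 |S-G(\nu+\theta\omega)\otimes\nu|+|L-G\theta\,\omega\otimes\nu|\le G^{1/2}
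\end{equation}
at $a=a_*$ for $0\le t\le1/(G\theta^2)$.
\end{defin}

Let $\vp$ have level $j$, let $a_*\in\mathcal N$, and let $U\subset\Sigma$ be the ball of radius $1/\mu$ around $a_*$. Take $\xi\in\Sigma$ with $1\le|F(0,a_*)^{-\top}\xi|\le2$. On $[0,T]\times U$ put $\zeta=F^{-\top}\xi$, and let $\Pi$ be the orthogonal projection onto $\zeta^\perp$. The symbol of $\cA$ at $\xi$ is
\[
 A=F^{-1}\Pi SF,\qquad\text{and}\qquad \xi^\top A=0 .
\]
For a weight $\cE\colon[0,T]\to(0,1]$ with $\cE(0)=1$, we call a function of $(t,a)$ \emph{damped} if it and each of its $a$-derivatives are bounded by $\mu^C\cE(t)$.

\begin{defin}\label{def:wave}
A \emph{wave} at $a_*$ is a choice of $\xi$, $\cE$ and a field $b^*$ with the following properties. All fields take values in $\Sigma\cap\xi^\perp$.
\begin{enumerate}
\item[(W1)] The equation $\partial_tb+Ab=z$ has a linear solution operator, acting for each $a$ separately, that takes damped fields to damped fields.
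\item[(W2)] The field $b^*$ is damped and $\partial_tb^*+Ab^*=0$. The vector $\eta=Fb^*$ satisfies $|\eta|\le C\mu\cE$, and $\zeta\cdot S\eta\ge0$ whenever $\cE(t)>\eps^j$.
\item[(W3)] At $(0,a_*)$ we have $S\eta\otimes\zeta=\mu(\nu'+\theta'\omega')\otimes\nu'$, with orthonormal $\nu',\omega'\in\Sigma$ and $\theta'\in[\theta_{j+1}/2,2\theta_{j+1}]$.
\end{enumerate}
\end{defin}

\begin{lem}\label{lem:wave}
For large $j$, a solution of level $j$ with a $j$-layer at $a_*\in\mathcal N$ carries a wave at $a_*$ such that $\cE(t)\le\eps^j$ for $t\ge4/(\mu_j\theta_j^2)$.
\end{lem}

\begin{proof}
Call a quantity \emph{negligible} if it is $O(\theta^{-C}G^{-1/2})$. Such a quantity is eventually smaller than any fixed power of $\theta$. The Lipschitz constants of $F^{\pm1}$, $S$ and $L$ are at most $k_j^C$. Hence~\eqref{eq:layer} holds throughout $U$ with the bound $2G^{1/2}$.

\emph{The covector.} Put
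\[
 \bar\theta=\theta+\theta_{j+1},\qquad\tau=\frac1{G\theta\bar\theta},\qquad\zeta^0(t)=(1-t/\tau)\nu+\bar\theta\omega,
\]
and $\xi=F(0,a_*)^\top\zeta^0(0)$. We have $\dot\zeta=-L^\top\zeta$. The vector $\zeta^0$ solves this equation with $L$ replaced by the nilpotent matrix $G\theta\,\omega\otimes\nu$, whose propagator on $[0,\tau]$ is $O(1/\theta)$. By Duhamel's formula, $\zeta-\zeta^0$ is negligible on $[0,\tau]\times U$.

\emph{The amplitude.} For any solution $b\perp\xi$ of $\partial_tb+Ab=z$, the vector $\eta=Fb$ is orthogonal to $\zeta$ and
\begin{equation}\label{eq:amp}
 \dot\eta=L\eta-\Pi S\eta+Fz .
\end{equation}
Let $\mathbf e=(\bar\theta\nu-(1-t/\tau)\omega)/|\zeta^0|$, and let $P$ be the orthogonal projection onto $\{\nu,\omega\}^\perp$. Then $\alpha=\mathbf e\cdot\eta$ and $\beta=P\eta$ are coordinates on $\zeta^\perp$, and $\eta-\alpha\mathbf e-\beta$ is a negligible multiple of $|\eta|$. Also $\dot{\mathbf e}$ is parallel to $\zeta^0$ and $|\dot{\mathbf e}|\le G$. Using~\eqref{eq:layer}, equation~\eqref{eq:amp} becomes on $[0,\tau]$
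\begin{equation}\label{eq:split}
 \dot\alpha=-\kappa\alpha+\mathcal R_1(\alpha,\beta)+\mathbf e\cdot Fz,\qquad
 \dot\beta=\mathcal R_2(\alpha,\beta)+PFz .
\end{equation}
Here $\kappa=G(\mathbf e\cdot\nu)^2=G\bar\theta^2/|\zeta^0|^2$, and the $\mathcal R_i$ are linear maps with $\tau\|\mathcal R_i\|$ negligible.

Define $\cE(t)=\exp\big(-\int_0^{\min(t,\tau)}\kappa\big)$. For large $j$,
\[
 \int_0^\tau\kappa=\frac{\bar\theta}{\theta}\int_0^1\frac{dx}{x^2+\bar\theta^2}=\frac1\theta\arctan\frac1{\bar\theta}\ge\frac{(j!)^3}{2}\ge j\log k .
\]
So $\cE\le\eps^j$ for $t\ge\tau$, and $\tau\le4/(\mu_j\theta_j^2)$.

The component $\beta$ does not decay, so we prescribe it at time $\tau$, and prescribe $\alpha$ at time $0$. Integrate the first equation in~\eqref{eq:split} forwards and the second backwards. Since $\cE$ decreases, the terms $\mathcal R_i$ define an operator of negligible norm for $\sup_{[0,\tau]}|\cdot|/\cE$. Hence this two-point problem is uniquely solvable. For $t\ge\tau$, equation~\eqref{eq:amp} gives $\eta\cdot\dot\eta=-\eta\cdot K\eta+\eta\cdot Fz$, and $K\ge-R$. Altogether,
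\begin{equation}\label{eq:green}
 \sup_{[0,T]}\frac{|\eta|}{\cE}\le C\Big(|\alpha(0)|+\frac{|\beta(\tau)|}{\cE(\tau)}+\sup_{[0,T]}\frac{|Fz|}{\cE}\Big).
\end{equation}
An $a$-derivative of $b$ solves a problem of the same kind. Its source and boundary data involve derivatives of $z$ and lower derivatives of $b$, with coefficients bounded by $k_j^C$. Thus~\eqref{eq:green}, with $\alpha(0)=0$ and $\beta(\tau)=0$, gives (W1). In case (c) the solutions are $\Sigma$-valued by uniqueness, because the problem is invariant under $x_2\mapsto-x_2$.

\emph{The leading term.} Take $z=0$, $\alpha(0)=1$ and $\beta(\tau)=0$. On $[0,\tau]$ the difference $\eta/\cE-\mathbf e$ is negligible. Up to negligible errors, therefore,
\[
 \frac{S\eta}{G\cE}=\frac{\bar\theta}{|\zeta^0|}(\nu+\theta\omega),\qquad
 \frac{\zeta\cdot S\eta}{G\cE}=\frac{\bar\theta\,(1-t/\tau+\theta\bar\theta)}{|\zeta^0|}\ge\frac{\theta^3}{2}.
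\]
So $\zeta\cdot S\eta>0$ on $[0,\tau]\times U$. At $(0,a_*)$ we have $\zeta\cdot S\eta\ge1$, and the tangent of the angle between $S\eta$ and $\zeta$ is $\theta_{j+1}(1+o(1))$. Multiply the solution by the constant that makes $\zeta\cdot S\eta=\mu$ at that point. This gives (W2) and (W3), with $\nu'=\zeta/|\zeta|$.
\end{proof}

\section{Insertion of a wave}\label{sec:insert}

Let $\vp$ be a solution of level $j$ that carries a wave at $a_*$. We look for a new solution near $\vp\circ\Psi$, where $\Psi$ is the flow of a divergence-free field $W$. By right-invariance, the residual of $\vp\circ\Psi$ in~\eqref{eq:ode} is
\begin{equation}\label{eq:residual}
 r=\Big(FW-\PP_\vp\big(f(\Psi^{-1},\vp)-f(\id,\vp)\big)\Big)\circ\Psi .
\end{equation}
We start the flow from $\Psi(-1)=\id$ and use $W$ on $[-1,0)$ as a free control. This makes $\Psi(0)$ exactly volume-preserving. On $[-1,0)$ we set $\cE=1$ and $\cQ=\PP$.

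\subsection{The two-scale expansion}
Let $\ell(a)=\xi\cdot(a-a_*)$ on $U$, and on $\Gamma U$ write $\xi$ for $\nabla\ell$. A \emph{profile} is an equivariant field
\[
 b(t,a,\sigma)=\bar b(t,a)+\tilde b(t,a,\sigma),\qquad\sigma\in\R/2\pi\mathbb Z,
\]
where $\tilde b$ has zero mean in $\sigma$ and compact support in $\Gamma U$. It is \emph{admissible} if each Sobolev norm of $\bar b$ is at most $\mu^C$ and each $\partial_\sigma^l\tilde b$ is damped. The substitution $[b]=b(t,a,k\ell(a))$ satisfies
\[
 \eps\nabla[b]=[\dd b],\qquad\dd=\xi\,\partial_\sigma+\eps\nabla .
\]

\begin{lem}\label{lem:Q}
There are linear operators $\cQ_i$ on admissible profiles of zero mean such that the formal series $\cQ^\eps=\sum\eps^i\cQ_i$ satisfies $\dd\cdot\cQ^\eps=0$, and
\[
 \Big\|\cQ[z]-\sum_{i\le N}\eps^i[\cQ_iz]\Big\|_{H^l}\le\eps^{N-l}\mu^C .
\]
For $t\ge0$ we have $\cQ_0=F^{-1}\Pi$. For $t<0$, $\cQ_0$ is the orthogonal projection onto $\xi^\perp$.
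\end{lem}

\begin{proof}
We treat $t\ge0$; for $t<0$ replace $\vp$ by $\id$. The equation
\[
 \dd\cdot(F^{-1}F^{-\top}\dd\pi)=\dd\cdot(F^{-1}z)
\]
has leading operator $|\zeta|^2\partial_\sigma^2$. So it has a formal solution $\pi=\sum\eps^i\pi_i$ of zero mean. Each $\pi_i$ arises from $z$ by applying $\partial_a$ and $\partial_\sigma^{\pm1}$ and multiplying by coefficients whose derivatives are at most $\mu^C$. Set $\cQ^\eps z=F^{-1}(z-F^{-\top}\dd\pi)$.

Truncate $\pi$ at order $N$ in this formula and substitute, and call the resulting field $X$. Then $\cQ[z]=\cQ(FX)$ and $\|\Div X\|_{H^l}\le\eps^{N-l}\mu^C$. The difference $X-\cQ(FX)$ is the pull-back under $\vp$ of $\nabla\Delta^{-1}((\Div X)\circ\vp^{-1})$. The argument of $\nabla\Delta^{-1}$ has zero integral and support in a fixed bounded set. On such functions $\nabla\Delta^{-1}$ is bounded in $H^l$, so~\eqref{eq:comp} concludes the proof.
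\end{proof}

On $\sigma$-independent profiles we let $\cQ^\eps=\cQ$. Write $\Psi^{-1}=\id+\eps[b]$ and $W=\eps[w]$. The transport equation for $\Psi^{-1}$ and the condition $r=0$ then become
\begin{equation}\label{eq:formal}
\begin{gathered}
 \partial_tb+w+(w\cdot\dd)b=0,\qquad b(-1)=0,\\
 w=\begin{cases}\cQ^\eps v,&t<0,\\ \eps^{-1}\cQ^\eps\big(f(a+\eps b,\vp)-f(a,\vp)\big),&t\ge0.\end{cases}
\end{gathered}
\end{equation}
Here the control $v$ is independent of $t$, has zero mean, and is orthogonal to $\xi$.

Choose $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi(a_*)=1$. Choose a periodic function $h$ of zero mean with
\begin{equation}\label{eq:h}
 h'(0)=1,\qquad-\mu^{-2}\le h'\le1 .
\end{equation}
For $h'$ one can take a bump of width $\mu^{-3}$, minus its mean, suitably normalized. Each derivative of $\chi$ and $h$ is then at most $\mu^C$.

\begin{lem}\label{lem:formal}
System~\eqref{eq:formal} has a formal solution $(b,w,v)=\sum_{i\ge0}\eps^i(b_i,w_i,v_i)$ with admissible coefficients, such that $\xi\cdot b_0=\xi\cdot w_0=0$ and
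\[
 b_0=\chi h(\sigma)b^*,\qquad w_0=Ab_0\qquad\text{for }t\ge0 .
\]
\end{lem}

\begin{proof}
At order zero use these formulas, together with $v_0=-b_0(0)$ and $b_0(t)=(1+t)b_0(0)$ for $t<0$.

Let $i\ge1$, and call an expression \emph{known} if it involves only coefficients of index less than $i$. Known expressions are admissible. Indeed, a product depends on $\sigma$ only if one of its factors does, and such a factor is damped. Up to known terms,
\[
 w_i=v_i\quad(t<0),\qquad w_i=\cA\bar b_i+A\tilde b_i\quad(t\ge0).
\]
Recall that $\xi\cdot w_0=0$, $\xi\cdot v_i=0$ and $\xi^\top A=0$. So the only unknown term of order $i$ in $(w\cdot\dd)b$ is $(\xi\cdot\cA\bar b_i)\partial_\sigma b_0$ for $t\ge0$, and this term has zero mean.

The mean of the equation thus prescribes $\partial_t\bar b_i$ for $t<0$ and $(\partial_t+\cA)\bar b_i$ for $t\ge0$. By Lemma~\ref{lem:linear}, $\bar b_i$ is admissible. What remains is
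\begin{equation}\label{eq:osc}
 \partial_t\tilde b_i=z_i-v_i\quad(t<0),\qquad\partial_t\tilde b_i+A\tilde b_i=z_i\quad(t\ge0),
\end{equation}
where $z_i$ is admissible, has zero mean, and does not depend on $v_i$.

First solve~\eqref{eq:osc} with $v_i=0$. The components of $\dd$ commute and $\dd\cdot w=0$. Therefore the Jacobian $J=\det(I+\partial_\sigma b\otimes\xi+\eps Db)$ satisfies $\partial_tJ+w\cdot\dd J=0$ modulo $\eps^{i+1}$. Since $J(-1)=1$ and $\xi\cdot w_0=0$, it follows order by order that $J=1$ modulo $\eps^{i+1}$. On the other hand,
\[
 J=1+\xi\cdot\partial_\sigma b+\eps\cdot(\text{a polynomial in }\eps,\ \xi,\ \partial_\sigma b,\ Db).
\]
Hence $\xi\cdot\partial_\sigma b_i$ is known, and the component of $\tilde b_i$ along $\xi$ is damped.

The component orthogonal to $\xi$ now solves, for $t\ge0$, an equation as in (W1) with a damped source. Switching on $v_i$ subtracts $v_i$ from its value at $t=0$. It changes neither $\bar b_i$ nor $\xi\cdot\tilde b_i$. Choose $v_i$ so that we obtain the solution provided by (W1). The solution operator acts for each $(a,\sigma)$ separately, so it preserves supports and zero means and commutes with $\partial_\sigma$. Thus $b_i$, $w_i$ and $v_i$ are admissible.
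\end{proof}

\subsection{The new solution}

\begin{prop}\label{prop:step}
There are exponents $d_l\ge1$, depending only on $l$, $M$, $c$ and $R$, with the following property. For each $m\ge2s$ there is $j(m)$ such that, if $j\ge j(m)$, there is an equivariant solution $\vp'$ on $[0,T]$ for which the following hold.
\begin{enumerate}
\item[(i)] $|\vp'(0)|_l\le k^{d_l}|\vp(0)|_l$ and $|\vp'(t)|_l\le(k\,|\vp'(0)|_l)^{d_l}$ for all $l\ge s$.
\item[(ii)] $\|\vp'-\vp\|_{L^\infty}+\|Y'-Y\|_{L^\infty}\le\eps^{1/2}$. Moreover $\|\vp'(t)-\vp(t)\|_{H^m}\le\eps^{1/2}$ whenever $\cE(t)\le\eps^j$.
\item[(iii)] If $K\ge-\lambda$, then $K'\ge-\lambda-\mu^{-1/2}$.
\item[(iv)] $\vp'$ has a $(j+1)$-layer at a point $a_*'\in\Sigma$ with $|a_*'-a_*|\le\eps^{1/2}$.
\end{enumerate}
\end{prop}

It is essential that the exponents $d_l$ do not depend on $(p_m)$. Only the threshold $j(m)$ does.

\begin{proof}
We take a truncation order $N$ that is large in terms of $m$. We then take $j$ so large that the finitely many factors $\mu^C$ below are at most $k^{1/4}$. The letter $d$ denotes exponents that depend only on $m$, $M$, $c$ and $R$, and in particular not on $N$.

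\emph{Step 1: the rearrangement.} Put $\Theta=\id+\sum_{i\le N}\eps^{i+1}[b_i]$ and
\[
 W=\begin{cases}\mathbf 1_{|\nabla|\le k^2}\,\PP\sum_{i\le N}\eps^{i+1}[v_i],&t<0,\\
 \cQ\big(f(\Theta,\vp)-f(\id,\vp)\big),&t\ge0.\end{cases}
\]
This field is divergence-free and equivariant. The Fourier cut-off changes it in $H^l$ by at most $k^{-2N}k^{l+N}\mu^C$. Let $\varrho=\partial_t\Theta+W\cdot\nabla\Theta$. By Taylor's formula and Lemmas~\ref{lem:Q} and~\ref{lem:formal},
\begin{equation}\label{eq:W}
 \Big\|W-\sum_{i\le N}\eps^{i+1}[w_i]\Big\|_{H^{2m+s}}+\|\varrho\|_{H^{2m+s}}\le k^{d-N}.
\end{equation}
In particular $\|W\|_{H^l}\le k^{3l}$ for $l\le2m+s$. For $t<0$ this bound holds for \emph{all} $l$, because of the cut-off.

Let $\Psi$ be the flow of $W$ with $\Psi(-1)=\id$. Then
\begin{equation}\label{eq:inverse}
 \Theta\circ\Psi=\id+\int_{-1}^t\varrho\circ\Psi .
\end{equation}
We have $D\Theta=I+[\partial_\sigma b_0]\otimes\xi+O(\eps\mu^C)$ and $\xi\cdot b_0=0$, so the inverse of this matrix is $O(\mu^C)$. Differentiating~\eqref{eq:inverse} and using Gr\"onwall's inequality gives $|D\Psi|\le k$. Each higher derivative of $\Psi$ solves a linear equation with fundamental matrix $D\Psi$. Its source involves only derivatives of $W$ and lower derivatives of $\Psi$. By induction,
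\begin{equation}\label{eq:Psi}
 |\Psi(t)|_l\le k^{d_l}\qquad\text{if }s\le l\le2m,\text{ or if }l\ge s\text{ and }t\le0 .
\end{equation}
Together with~\eqref{eq:comp} and~\eqref{eq:inverse}, this yields
\begin{equation}\label{eq:ThetaPsi}
 \|\Theta-\Psi^{-1}\|_{H^{2m}}\le k^{d-N}.
\end{equation}

\emph{Step 2: the approximate solution.} Let $\bar\vp=\vp\circ\Psi$ on $[0,T]$. Since $|\vp|_{2m}\le k$, we may enlarge $d_l$ so that $|\bar\vp|_l\le k^{d_l}$ for $l\le2m$. By~\eqref{eq:residual} and~\eqref{eq:ThetaPsi}, the residual is at most $k^{d-N}$ in $H^{s+1}$.

The inverse of $\bar\vp$ is $\Psi^{-1}\circ\vp^{-1}$, and its Eulerian velocity is $(\dot\vp+FW)\circ\vp^{-1}$. Differentiate these and use~\eqref{eq:W} and~\eqref{eq:ThetaPsi}. Up to uniform errors $O(\eps\mu^C)$, we get
\begin{equation}\label{eq:matrices}
\begin{aligned}
 \bar S\circ\Psi^{-1}&=S+\chi h'(k\ell)\,S\eta\otimes\zeta,\\
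 \bar L\circ\Psi^{-1}&=L+\chi h'(k\ell)\,\Pi S\eta\otimes\zeta,\\
 \bar K\circ\Psi^{-1}&=K+\chi h'(k\ell)\,\frac{\zeta\cdot S\eta}{|\zeta|^2}\,\zeta\otimes\zeta .
\end{aligned}
\end{equation}
By (W2), $|\zeta\cdot S\eta|\le\mu k_j^C\cE$. If $\cE\le\eps^j$, the last term in~\eqref{eq:matrices} is $O(\eps)$. Otherwise $\zeta\cdot S\eta\ge0$, and by~\eqref{eq:h} that term is bounded below by $-k_j^C/\mu$. Hence $K\ge-\lambda$ implies $\bar K\ge-\lambda-\frac12\mu^{-1/2}$.

Furthermore $\Psi-\id$, $\bar\vp-\vp$ and $\bar Y-Y$ are uniformly $O(\eps\mu^C)$. In particular $\bar\vp$ is $(R+1)$-stable. If $\cE(t)\le\eps^j$, then, as $\bar b_0=0$,
\[
 \|\Theta(t)-\id\|_{H^m}\le(\eps^2+\eps^{j-m})\mu^C\le\eps .
\]
At such times $\|\Psi-\id\|_{H^m}\le C\eps$, and so $\|\bar\vp-\vp\|_{H^m}\le\eps\mu^C$.

\emph{Step 3: the exact solution.} Apply Proposition~\ref{prop:shadow} with $\Lambda=k^{d_{2s}}$, and call the solution $\vp'$. Then (i) follows from~\eqref{eq:comp}, \eqref{eq:Psi} and~\eqref{eq:allnorms}, after enlarging $d_l$. Interpolating~\eqref{eq:close} with the bounds in $H^{2m}$ gives $\|\vp'-\bar\vp\|_{H^m}\le k^{d-N/2}$. By~\eqref{eq:close}, the quantities $Y$, $S$, $L$, $K$ of the two paths differ uniformly by at most $k^{d-N}$. For large $N$ all these differences are below $\eps$. So (ii) and (iii) follow from Step 2.

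\emph{Step 4: the new layer.} Let $a_*'=\Psi(0)^{-1}(a_*)$ and $a(t)=\Psi(t)(a_*')$. We have $W=O(\eps\mu^C)$ and, since $\xi\cdot w_0=0$, also $W\cdot\nabla\ell=O(\eps^2\mu^C)$. Hence $a(t)-a_*$ and $k\ell(a(t))$ are both $O(\eps\mu^C)$. By~\eqref{eq:matrices},
\begin{align*}
 S'(t,a_*')&=(S\eta\otimes\zeta)(t,a_*)+O(k_j^C),\\
 L'(t,a_*')&=(\Pi S\eta\otimes\zeta)(t,a_*)+O(k_j^C).
\end{align*}
By (W3), the leading terms at $t=0$ are $\mu(\nu'+\theta'\omega')\otimes\nu'$ and $\mu\theta'\omega'\otimes\nu'$. Their time derivatives are at most $\mu k_j^C$. For $t\le1/(\mu\theta'^2)$ the total error is therefore at most $k_j^C\theta'^{-2}\le\mu^{1/2}$. This is (iv).
\end{proof}

\section{Blow-up of the gradient flow}\label{sec:proof}

It remains to start the iteration and pass to the limit. We prove Theorem~\ref{teo:main} together with its equivariant form. In that form, $\psi$ is equivariant, $a_0\in\Sigma$ is regular, and $\partial_af(a_0,\psi(a_0))$ does not vanish on $\Sigma$; the conclusion is that $\vp$ can be taken equivariant.

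\begin{proof}[Proof of Theorem~\ref{teo:main}]
If $\partial_af\equiv0$, then $Y$ is a fixed curl-free field. So $\PP Y$ is constant and all solutions are global. Otherwise $\psi$ and $a_0$ as in the statement exist, because $\Dv(M)$ acts transitively on $\R^n$. It therefore suffices to prove the second assertion.

\emph{The first wave.} Let $x_0=\psi(a_0)$ and choose $b_\circ\in\Sigma$ with $e:=\partial_af(a_0,x_0)b_\circ\ne0$. Let $\mathcal J$ generate the rotations of a two-dimensional subspace of $\Sigma$ that contains $e$ and $D\psi(a_0)b_\circ$. On $\Sigma$, multiply the field $\mathcal J(x-x_0)$ by a radial cut-off that equals $1$ near $x_0$ and has small support. In case (c), multiply also by $(x_0)_1/x_1$. The equivariant extension is divergence-free. Its flow $\Phi_\alpha$ fixes $x_0$ and has derivative $\exp(\alpha\mathcal J)$ on $\Sigma$ there.

Consider the solutions of~\eqref{eq:ode} with data $\Phi_\alpha\circ\psi$, $0\le\alpha\le2\pi$. By compactness and Lemma~\ref{lem:noloss}, they exist on a common interval $[0,T]$ with $T<\min(\delta,1)$. They are $R_0$-stable and satisfy $|\vp(t)|_m\le2^{\bar p_m}$, for some $R_0$ and $\bar p_m$. If the cut-off and $T$ are small, they stay within $\delta/2$ of $\psi$.

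Given a large integer $j_0$, choose $\alpha$ so that $\eta=F(0,a_0)b_\circ$ makes the angle $\pi/2-\arctan\theta_{j_0+1}$ with $e$. Call this solution $\vp_{j_0}$. Choose $\xi$ so that $\zeta(0,a_0)$ is the normalized component of $e$ orthogonal to $\eta$. Then $\xi\cdot b_\circ=0$, and at $(0,a_0)$
\[
 S\eta=e=(\zeta\cdot e)\big(\zeta+\theta_{j_0+1}\eta/|\eta|\big),\qquad\zeta\cdot e\ge|e|/2 .
\]
Solve $\partial_tb^*+Ab^*=0$ with the constant datum $\mu_{j_0+1}b_\circ/(\zeta(0,a_0)\cdot e)$. After decreasing $T$, independently of $j_0$, we have $\zeta\cdot SFb^*>0$ on $[0,T]\times U$ for all large $j_0$. With $\cE\equiv1$, and the initial value problem in (W1), this is a wave at $a_0$.

\emph{The iteration.} Let $\mathcal N$ be a small closed ball around $a_0$ in $\Sigma$. Put $R=R_0+1$, take $d_m$ from Proposition~\ref{prop:step}, and set
\[
 p_m=d_m(1+\bar p_m+2d_m).
\]
This fixes the thresholds $j(m)$. Let $m_j$ be the largest $m\in[2s,j]$ with $j(m)\le j$, so that $m_j\to\infty$. Starting from a large $j_0$, obtain $\vp_{j+1}$ from $\vp_j$ by Proposition~\ref{prop:step} with $m=m_j$.

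We check that the process continues. Since $\prod_{i\le j}k_i\le k_j^2$, property (i) gives $|\vp_j(0)|_m\le k_j^{\bar p_m+2d_m}$, and then $|\vp_j(t)|_m\le k_j^{p_m}$. The increments in (ii), (iii) and (iv) have arbitrarily small sums if $j_0$ is large. So each $\vp_j$ is $R$-stable, stays within $\delta$ of $\psi$, and for $j>j_0$ has a $j$-layer at a point of $\mathcal N$. Lemma~\ref{lem:wave} supplies the next wave.

\emph{The limit.} By (ii), $\vp_j\to\vp$ and $Y_j\to Y$ uniformly on $[0,T]\times M$. Since $4/(\mu_j\theta_j^2)\to0$, the sequence $\vp_j-\id$ also converges in $C([t_0,T];H^m)$ for all $t_0>0$ and all $m$. Hence $\vp$ solves~\eqref{eq:ode} in $\Dv(M)$ on $(0,T]$.

We claim that $Y(0)$ is not Lipschitz. We have $DY_j\circ\vp_j=S_j+\nabla_x^2c$, and the last term is bounded. By~\eqref{eq:layer}, $|DY_j(0)|\ge\mu_j/2$ at some point, while $|D^2Y_j|\le k_j^C$ everywhere. So $Y_j(0)$ has a difference quotient of size at least $\mu_j/4$ between two points at distance $k_j^{-C}$. Because $\|Y(0)-Y_j(0)\|_{L^\infty}\le2k_{j+1}^{-1/2}$, the same quotient for $Y(0)$ is at least $\mu_j/8$ for large $j$. This proves the claim.

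As $t\to0$, $Y(t)\to Y(0)$ uniformly. By lower semicontinuity of the Lipschitz constant, $\|DY(t)\|_{L^\infty}\to\infty$. The path $t\mapsto\vp(T-t)$ is the required solution of~\eqref{eq:flow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:appl}]
For part 1, take the cost of Example~\ref{ex:mre}, with $q_0\not\equiv0$ supported away from the axis. Let $\psi=\id$, let $a_0\in\Sigma$ satisfy $\nabla(q_0^2)(a_0)\ne0$, and let $\delta$ be half the distance from $\operatorname{supp}q_0$ to the axis. The equivariant form of Theorem~\ref{teo:main} gives a smooth solution $B=qZ$ of~\eqref{eq:mre} on $[0,T)$. The function $q$ is bounded and supported in a fixed compact set off the axis.

Since $Y=q^2(x_1,x_2,0,\dots,0)$, we have $\|\nabla q\|_{L^\infty}\to\infty$. The antisymmetric part of $DB$ is, up to a bounded term, that of $Z\otimes\nabla q$. As $\nabla q\perp Z$, the current diverges.

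For uniqueness, let $(B_1,u_1)$ be another solution in $H^\infty$, and put $b=B_1-B$ and $w=u_1-u$. In the energy estimate, the terms $\int(B_1\cdot\nabla w)\cdot b$ and $\int(B_1\cdot\nabla b)\cdot w$ cancel. This leaves
\[
 \frac12\frac{d}{dt}\|b\|_{L^2}^2+\|w\|_{L^2}^2\le2\|DB\|_{L^\infty}\|b\|_{L^2}\|w\|_{L^2}+\|Du\|_{L^\infty}\|b\|_{L^2}^2,
\]
so $b(0)=0$ implies $b=0$.

For part 2, take $c(a,x)=\frac12|x-y_*(a)|^2$ and $\psi=\id$. The mixed Hessian is $-Dy_*$, which vanishes nowhere. The map $y=y_*\circ\vp^{-1}$ is a diffeomorphism with the same image measure as $y_*$, and $Y=\id-y$. So $y$ solves~\eqref{eq:aht}, and Theorem~\ref{teo:main} gives the claim. For the cube we use the symmetry group (b). Equivariant diffeomorphisms preserve $[0,1]^n$, and equivariant velocity fields are tangent to its faces.
\end{proof}

\end{document}
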